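\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notations}[thm]{Notations}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\adj}{adj}

\title[Puiseux arcs and the number of topological types of plane curves]
{Puiseux arcs \\ and \\ the number of topological types of plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

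\begin{document}

\begin{abstract}
We show that reduced complex plane curves of degree $d$, with arbitrary singularities, have $\exp(\Theta(d^2))$ embedded topological types. The number of equisingular families and the size of the largest Zariski tuple have the same order of growth. The upper bound follows from a statement valid in every dimension: the degrees of all the $\mu$-constant families of hypersurfaces of degree $d$ in $\PP^n$ with isolated singularities add up to at most $\exp(O(d^n))$. For every $\varepsilon>0$ and every large $d$ divisible by $6$, we also construct Zariski tuples made of at least $\exp(d^{2-\varepsilon})$ irreducible curves.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $C$ be a reduced curve of degree $d$ in the complex projective plane. Its \emph{topological type} is the homeomorphism class of the pair $(\PP^2,C)$. There are finitely many types in each degree, and their classification is a classical problem, see \cite{ACT,GLS2}. Zariski discovered in \cite{Zar} that the type is not determined by the singularities. Following Artal Bartolo \cite{Art}, a collection of curves with the same combinatorics and pairwise distinct topological types is called a \emph{Zariski tuple}.

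Since a complete classification is out of reach, one asks how fast the number of types, and the size of Zariski tuples, grow with $d$. For isotopy types of nonsingular \emph{real} curves, Orevkov and Kharlamov proved in \cite{OK} that the answer is $\exp(\Theta(d^2))$. In the complex case, Artal Bartolo and Tokunaga obtained arbitrarily large Zariski tuples in \cite{AT}. Using dessins d'enfants, Degtyarev constructed in \cite{Deg} tuples of irreducible curves whose size is exponential in $d$. To our knowledge this was the fastest known growth for Zariski tuples, and neither order of growth had been determined. For upper bounds, the natural tool is B\'ezout's theorem. However, conditions of degree polynomial in $d$ on about $d^2/2$ coefficients only lead to bounds of the form $\exp(O(d^2\log d))$.

In this article we determine both orders of growth, with no restriction on the singularities. Let $T(d)$ be the number of topological types, $Z(d)$ the largest size of a Zariski tuple, and $F(d)$ the number of irreducible equisingular families. Theorem \ref{thm:main} states that
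\[
\exp\Big(\frac{\log 2}{18}\,d^2-O(d\log d)\Big)\le Z(d)\le T(d)\le F(d)\le \exp(53\,d^2).
\]

More precisely, Theorem \ref{thm:degree} bounds by $\exp(O(d^n))$ the sum of the degrees of all the $\mu$-constant families of hypersurfaces of degree $d$ in $\PP^n$. These families may be singular, reducible or of excess dimension. We describe a singular point of Milnor number $\mu$ by truncations of the $\mu$ Puiseux solutions of an equation $\nabla f(x)=sv$. This takes $O(\mu)$ unknowns, whatever the singularity is. Two factorials then remove the logarithm from the B\'ezout bound. One comes from the orderings of the singular points, as in the classical enumeration of nodal curves. The other comes from giving weight $j$ to the $j$-th coefficient of an arc.

Finally, the curves giving the lower bound are reducible, but Theorem \ref{thm:irr} shows that the exponent $2$ is also the right one for irreducible curves: they form Zariski tuples of size $\exp(d^{2-o(1)})$. We do not know whether they reach $\exp(cd^2)$ for some $c>0$. In both constructions the curves are distinguished by known invariants, namely the splitting of lines in a double cover \cite{Shi,GM,BO} and Zariski's triple covers \cite{Zar}. What is new is the number of values these invariants are shown to take.

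\section{Puiseux arcs of a gradient}\label{sec:arcs}

\begin{notations}
Let $n\ge2$ and let $f$ be in $\CC[x_1,\dots,x_n]$. We denote by $\nabla f$ its gradient, by $H_f$ its Hessian matrix and by $\adj H_f$ the adjugate matrix. We denote by $\KK=\bigcup_q\CC((s^{1/q}))$ the field of Puiseux series. The order of a vector is the smallest order of its coordinates. For $p$ and $v$ in $\CC^n$, a \emph{$v$-root of $f$ at $p$} is a vector $x$ in $\KK^n$ such that
\[
\nabla f(x)=sv\quad\text{and}\quad \ord_s(x-p)>0.
\]
\end{notations}

\subsection{Roots and Milnor number}

\begin{lem}[Number of roots]\label{lem:number}
If $p$ is an isolated critical point of $f$ with Milnor number $\mu$, then for every $v$ there are at most $\mu$ distinct $v$-roots of $f$ at $p$.
\end{lem}

\begin{proof}
The map $u=\nabla f(x)$ makes $\CC[[x-p]]$ a free $\CC[[u]]$-module of rank $\mu$. Its base change along $\CC[[u]]\to\KK$, $u\mapsto sv$, is a $\KK$-algebra of dimension $\mu$. Distinct roots define distinct $\KK$-algebra morphisms from this algebra to $\KK$.
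\end{proof}

\begin{lem}[Roots in a generic direction]\label{lem:generic}
Let $p$ be an isolated critical point of $f$ with Milnor number $\mu$. For $v$ outside a proper algebraic subset of $\CC^n$, there are positive integers $q_1,\dots,q_r$ with sum $\mu$, and arcs $x_1,\dots,x_r$ in $p+t\,\CC\{t\}^n$, with the following properties.
\begin{enumerate}
\item We have $\nabla f(x_b(t))=t^{q_b}v$, and the $\mu$ series $x_b(\zeta s^{1/q_b})$, for $1\le b\le r$ and $\zeta^{q_b}=1$, are distinct.
\item We have $\ord_t\det H_f(x_b(t))\le nq_b$.
\item The difference of two of these $\mu$ series has order at most $n$ in $s$.
\end{enumerate}
\end{lem}

\begin{proof}
The germ $\nabla f:(\CC^n,p)\to(\CC^n,0)$ has a proper representative $U\to B$ of degree $\mu$, where $U$ is bounded and $p$ is the only preimage of $0$. It is an unramified covering outside an analytic hypersurface $\Delta$ of $B$, possibly empty. Let $v\ne0$ be outside the tangent cone of $\Delta$ at $0$. There is $\eta>0$ such that, for all small $s\ne0$, the ball of centre $sv$ and radius $\eta|s|$ does not meet $\Delta$.

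The preimage of a small punctured disc in $\CC v$ is a union of punctured discs, which cover it with degrees $q_b$. Their parametrizations are bounded, so they extend to $t=0$. This proves (1).

Put $s=t^{q_b}$. On the above ball, $\nabla f$ has a holomorphic inverse $\varphi$ with values in $U$ and with $\varphi(sv)=x_b(t)$. By Cauchy's inequalities, the entries of $D\varphi(sv)$ are $O(|s|^{-1})$. Hence $|\det H_f(x_b(t))|\ge c|s|^n$ for some $c>0$, which is (2).

Let $x$ and $x+\delta$ be two of the series. Taylor's formula gives $\ord_s(H_f(x)\delta)\ge2\ord_s\delta$. Multiplying by $\adj H_f(x)$, we get $\ord_s\det H_f(x)+\ord_s\delta\ge2\ord_s\delta$. Thus (3) follows from (2).
\end{proof}

\subsection{Truncation and lifting}

The next lemma is a form of the Newton--Hensel lemma, of the kind used by Greenberg \cite{Gre} and Tougeron \cite{Tou}. We include the proof because the exact orders matter.

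\begin{lem}[Newton lemma]\label{lem:newton}
Let $q\ge1$ and $0\le J\le K$ be integers. Let $\gamma$ in $\CC[[t]]^n$ satisfy $\ord_t\det H_f(\gamma)=J$. The following conditions are equivalent.
\begin{enumerate}
\item There is $x$ in $\CC[[t]]^n$ with $x\equiv\gamma \bmod t^{K+1}$ and $\nabla f(x)=t^qv$.
\item We have $\adj H_f(\gamma)\cdot(\nabla f(\gamma)-t^qv)\equiv0\bmod t^{K+J+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\det H_f(\gamma)=t^Ju$ with $u$ a unit, and let $E$ be the vector in (2). For $x=\gamma+t^{K+1}z$, Taylor's formula gives
\[
\adj H_f(\gamma)\cdot(\nabla f(x)-t^qv)=E+t^{K+J+1}uz+t^{2K+2}R(z),
\]
where $R$ is a polynomial map with coefficients in $\CC[[t]]$. The matrix $\adj H_f(\gamma)$ is invertible over $\CC((t))$. So (1) holds if and only if the right hand side vanishes for some $z$ in $\CC[[t]]^n$. This implies (2). Conversely, under (2) the equation reads
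\[
z=-u^{-1}\big(t^{-K-J-1}E+t^{K+1-J}R(z)\big).
\]
Since $K+1-J\ge1$, the right hand side is a $t$-adic contraction of $\CC[[t]]^n$, and it has a fixed point.
\end{proof}

\section{Families with constant Milnor numbers}

\subsection{Setting}

\begin{notations}
Let $d\ge2$. We denote by $\mathcal P$ the vector space of forms of degree $d$ in $n+1$ variables, and by $N=\binom{n+d}{n}$ its dimension. When an affine chart of $\PP^n$ is fixed, we identify a form with a polynomial in $n$ variables.

Let $\bmu=(\mu_1,\dots,\mu_k)$ be an unordered list of positive integers, with $k\ge0$. We denote by $V(\bmu)\subset\PP(\mathcal P)$ the constructible set of hypersurfaces which have exactly $k$ singular points, with Milnor numbers $\mu_1,\dots,\mu_k$. We use the same notation for the cone over it. If $V(\bmu)$ is not empty, B\'ezout's theorem applied to $\nabla f$, in a chart containing the singular points, gives
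\begin{equation}\label{eq:total}
\mu_1+\dots+\mu_k\le(d-1)^n.
\end{equation}
\end{notations}

\begin{lem}[Local description]\label{lem:local}
Let $f$ be in $V(\bmu)$, and let $B_1,\dots,B_k$ be small disjoint closed balls centred at its singular points. A form $f'$ close enough to $f$ belongs to $V(\bmu)$ if and only if, for each $i$, the hypersurface $f'=0$ has a singular point in $B_i$ with Milnor number at least $\mu_i$. In particular $V(\bmu)$ is locally closed.
\end{lem}

\begin{proof}
By compactness, the singular points of $f'=0$ lie in the balls. By conservation of number, the zeros of $\nabla f'$ in $B_i$ are isolated and their multiplicities add up to $\mu_i$. The equivalence follows. The condition obtained is closed near $f$, by upper semicontinuity of the Milnor number. A constructible set which is locally closed for the usual topology is locally closed for the Zariski topology.
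\end{proof}

\begin{defn}[$\mu$-constant families]
A \emph{$\mu$-constant family} is an irreducible component of some $V(\bmu)$. Its degree is the degree of its closure in $\PP(\mathcal P)$. We denote by $D_n(d)$ the sum of the degrees of all the $\mu$-constant families, for all $\bmu$.
\end{defn}

\subsection{A weighted B\'ezout inequality}

The following consequence of B\'ezout's theorem is well known.

\begin{lem}\label{lem:bezout}
Give positive rational weights $w_1,\dots,w_R$ to the coordinates of $\CC^R$. A system of any number of polynomial equations, all of weighted degree at most $1$, has at most $(w_1\cdots w_R)^{-1}$ isolated solutions.
\end{lem}

\begin{proof}
Choose a positive integer $D$ such that all the $Dw_j$ are integers. Choose $z^0$ in $\CC^R$ such that no isolated solution has $z_j=z_j^0$ for some $j$. The substitution $z_j=z_j^0+y_j^{Dw_j}$ is a finite map. It gives equations of degree at most $D$ in $y$, and each isolated solution has $\prod_j Dw_j$ distinct preimages, which are isolated solutions of the new system. Isolated solutions remain isolated when the equations are replaced by $R$ generic linear combinations of them. So the new system has at most $D^R$ isolated solutions, by \cite[Example 12.3.1]{Ful}.
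\end{proof}

\subsection{The total degree of the $\mu$-constant families}

\begin{thm}[Total degree]\label{thm:degree}
For all $n\ge2$ and $d\ge2$, we have
\[
\log D_n(d)\le N\log(3n)+\Big((3n)^n+n^2\log(6e)+\log(3n+3)\Big)d^n.
\]
In particular $D_n(d)\le\exp(O(d^n))$ for fixed $n$, and $D_2(d)\le\exp(53\,d^2)$.
\end{thm}

The proof occupies the next subsection. We cut the families by a linear space to obtain finitely many hypersurfaces. We attach to them solutions of explicit polynomial systems, we show in Proposition \ref{prop:isolated} that these solutions are isolated, and we count them with Lemma \ref{lem:bezout}.

\subsection{Proof of Theorem \ref{thm:degree}}

\subsubsection{Reduction to a finite set}
Fix integers $0\le c\le N-1$ and $k\ge0$. Let $D(c,k)$ be the sum of the degrees of the $\mu$-constant families of codimension $c$ whose members have $k$ singular points. Let $\Lambda\subset\mathcal P$ be a generic affine subspace of dimension $c$. The cones over these families meet $\Lambda$ in a set $\Sigma$ of exactly $D(c,k)$ points. By genericity, each $f$ in $\Sigma$ lies on only one irreducible component of the set $V(\bmu)$ containing it. Hence
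\begin{equation}\label{eq:isolated}
f\text{ is an isolated point of }V(\bmu)\cap\Lambda .
\end{equation}
Since $\Sigma$ is finite, we can fix an affine chart of $\PP^n$ containing the singular points of all the members of $\Sigma$. We then fix a vector $v$ for which Lemma \ref{lem:generic} holds at all these points.

\subsubsection{Patterns and their equations}

\begin{defn}[Pattern]
A \emph{pattern} is a sequence of $k$ nonempty ordered lists of pairs of integers
\[
\pi=\big((q_{i,b},J_{i,b})_{1\le b\le r_i}\big)_{1\le i\le k},
\]
such that $q_{i,b}\ge1$, $0\le J_{i,b}\le nq_{i,b}$ and $\sum_{i,b}q_{i,b}\le(d-1)^n$. We put $K_{i,b}=nq_{i,b}$.
\end{defn}

\begin{defn}[The system $S_\pi$]
The unknowns of $S_\pi$ are a polynomial $f$ in $\Lambda$, points $p_1,\dots,p_k$ in $\CC^n$, and vectors $a_{i,b,j}$ in $\CC^n$ for $1\le j\le K_{i,b}$. We put
\[
\gamma_{i,b}(t)=p_i+\sum_{j=1}^{K_{i,b}}a_{i,b,j}\,t^j .
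\]
The equations are, for all $i$ and $b$,
\begin{align}
f(p_i)&=0,\label{eq:S1}\\
\det H_f(\gamma_{i,b})&\equiv0 \mod t^{J_{i,b}},\label{eq:S2}\\
\adj H_f(\gamma_{i,b})\cdot\big(\nabla f(\gamma_{i,b})-t^{q_{i,b}}v\big)&\equiv0\mod t^{K_{i,b}+J_{i,b}+1}.\label{eq:S3}
\end{align}
\end{defn}

Let $f$ be in $\Sigma$, and let $p_1,\dots,p_k$ be an ordering of its singular points. Lemma \ref{lem:generic} provides integers $q_{i,b}$ and arcs $x_{i,b}$ at $p_i$. Put $J_{i,b}=\ord_t\det H_f(x_{i,b})$. By Lemma \ref{lem:generic}(2) and \eqref{eq:total}, these integers form a pattern $\pi$. Let $\gamma_{i,b}$ be the truncation of $x_{i,b}$ modulo $t^{K_{i,b}+1}$.

\begin{prop}\label{prop:isolated}
The point $(f,(p_i),(\gamma_{i,b}))$ is an isolated solution of $S_\pi$.
\end{prop}

\begin{proof}
Since $J_{i,b}\le K_{i,b}$, the order of $\det H_f(\gamma_{i,b})$ is exactly $J_{i,b}$. So \eqref{eq:S2} holds, and \eqref{eq:S3} follows from Lemma \ref{lem:newton}. Equation \eqref{eq:S1} is clear.

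Let $(f',(p'_i),(\gamma'_{i,b}))$ be a solution close to this one. The coefficient of $t^{J_{i,b}}$ in $\det H_{f'}(\gamma'_{i,b})$ is still nonzero. By \eqref{eq:S2}, this determinant has order exactly $J_{i,b}$. By \eqref{eq:S3} and Lemma \ref{lem:newton}, there are formal arcs $x'_{i,b}$ with
\[
x'_{i,b}\equiv\gamma'_{i,b}\bmod t^{K_{i,b}+1}\quad\text{and}\quad\nabla f'(x'_{i,b})=t^{q_{i,b}}v .
\]
Setting $t=0$ and using \eqref{eq:S1}, we see that $p'_i$ is a singular point of $f'=0$. It is an isolated critical point, because $(f',p'_i)$ is close to $(f,p_i)$.

Fix $i$. The $\mu_i$ Puiseux polynomials $\gamma_{i,b}(\zeta s^{1/q_{i,b}})$, with $\zeta^{q_{i,b}}=1$, are obtained from the $v$-roots of $f$ at $p_i$ by keeping the terms of exponent at most $n$. They are pairwise distinct by Lemma \ref{lem:generic}(3). This is an open condition, so the Puiseux polynomials $\gamma'_{i,b}(\zeta s^{1/q_{i,b}})$ are pairwise distinct too. The series $x'_{i,b}(\zeta s^{1/q_{i,b}})$ differ from them only by terms of exponent greater than $n$. They are therefore $\mu_i$ distinct $v$-roots of $f'$ at $p'_i$. By Lemma \ref{lem:number}, the Milnor number of $f'$ at $p'_i$ is at least $\mu_i$.

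By Lemma \ref{lem:local}, $f'$ belongs to the same $V(\bmu)$ as $f$, and \eqref{eq:isolated} gives $f'=f$. Then $p'_i=p_i$, since the singular points are isolated. Finally, $\gamma'_{i,b}$ is a truncation of one of the finitely many $v$-roots of $f$ at $p_i$. As it is close to $\gamma_{i,b}$, it is equal to it.
\end{proof}

\subsubsection{Counting}

\begin{lem}[Number of patterns]\label{lem:patterns}
There are at most $(3n+3)^{d^n}$ patterns.
\end{lem}

\begin{proof}
Fix $m=\sum q_{i,b}$. The integers $q_{i,b}$ are encoded by a row of $m$ dots, in which each gap either is unmarked, or separates two values of $b$, or separates two values of $i$. This leaves at most $3^m$ possibilities. There are then $\prod(nq_{i,b}+1)\le(n+1)^m$ choices for the $J_{i,b}$. We conclude by summing $(3n+3)^m$ over $0\le m\le(d-1)^n\le d^n-1$.
\end{proof}

\begin{lem}[Number of isolated solutions]\label{lem:solutions}
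Each system $S_\pi$ has at most
\[
(3n)^c\,(3nd)^{nk}\,(6e)^{n^2d^n}
\]
isolated solutions.
\end{lem}

\begin{proof}
We give
\begin{itemize}
\item weight $1/(3n)$ to each of the $c$ affine coordinates of $\Lambda$,
\item weight $1/(3nd)$ to each coordinate of $p_i$,
\item weight $j/(6K_{i,b})$ to each coordinate of $a_{i,b,j}$.
\end{itemize}
Every equation has degree at most $n$ in $f$. It involves a single point $p_i$, with degree at most $nd$, and at most one arc $\gamma_{i,b}$. In \eqref{eq:S2} and \eqref{eq:S3}, the equations are coefficients of powers $t^l$ with $l\le K_{i,b}+J_{i,b}\le2K_{i,b}$. In each monomial of such a coefficient, the indices $j$ of the factors coming from the $a_{i,b,j}$ add up to at most $l$. So each of the three groups of unknowns contributes at most $1/3$ to the weighted degree. By Lemma \ref{lem:bezout}, the number of isolated solutions is at most
\[
(3n)^c\,(3nd)^{nk}\prod_{i,b}\left(\frac{(6K_{i,b})^{K_{i,b}}}{K_{i,b}!}\right)^{n}.
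\]
We conclude with $K^K/K!\le e^K$ and $\sum K_{i,b}\le nd^n$.
\end{proof}

There are $k!\,D(c,k)$ pairs made of an element of $\Sigma$ and an ordering of its singular points. Each pair gives an isolated solution of some $S_\pi$, from which the pair can be read off. Lemmas \ref{lem:patterns} and \ref{lem:solutions} give
\[
D(c,k)\le(3n)^c\cdot\frac{\big((3nd)^n\big)^k}{k!}\cdot(6e)^{n^2d^n}(3n+3)^{d^n}.
\]
The sum of $(3n)^c$ over $0\le c\le N-1$ is at most $(3n)^N$, and the sum of the second factor over $k\ge0$ is $\exp((3nd)^n)$. This proves the general inequality. For $n=2$ we have $N\le\frac32d^2$, and
\[
\tfrac32\log6+36+4\log(6e)+\log9<53 .
\]
This completes the proof of Theorem \ref{thm:degree}.\qed

\section{Topological types of plane curves}

From now on $n=2$. The sets $V(\bmu)$ then form a partition of the space of reduced curves of degree $d$.

\subsection{Growth of the number of types}

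\begin{defn}[Combinatorial type, Zariski tuple]
As in \cite{ACT}, the \emph{combinatorial type} of a reduced curve consists of the degrees of its components, the topological types of its singular points, and the data of which local branch lies on which component. A \emph{Zariski tuple} is a set of curves with the same combinatorial type and pairwise distinct topological types. In degree $d$, we denote by
\begin{itemize}
\item $T(d)$ the number of topological types,
\item $F(d)$ the number of $\mu$-constant families,
\item $Z(d)$ the largest size of a Zariski tuple,
\item $Z_{\mathrm{irr}}(d)$ the largest size of a Zariski tuple of irreducible curves.
\end{itemize}
\end{defn}

\begin{rem}[Equisingularity]\label{rem:equi}
We use the following classical facts. In a holomorphic one-parameter family of reduced plane curve germs with constant Milnor number, the topological type and the multiplicity are constant \cite{LR}. Whitney's conditions then hold along the singular section \cite{Tei}. By Thom's first isotopy lemma \cite{Mat}, the pair $(\PP^2,C)$ is therefore locally topologically trivial along any holomorphic disc in $V(\bmu)$. Two points of an irreducible variety lie on an irreducible curve. So the topological type is constant on each $\mu$-constant family, and these families are exactly the irreducible equisingular families of \cite{GLS2}.
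\end{rem}

\begin{thm}[Growth of the number of topological types]\label{thm:main}
We have
\[
\exp\Big(\frac{\log2}{18}\,d^2-O(d\log d)\Big)\le Z(d)\le T(d)\le F(d)\le D_2(d)\le\exp(53\,d^2).
\]
In particular $\log Z(d)$, $\log T(d)$, $\log F(d)$ and $\log D_2(d)$ are all $\Theta(d^2)$.
\end{thm}

\begin{proof}
The second and the fourth inequalities are clear. The third is Remark \ref{rem:equi}, and the last is Theorem \ref{thm:degree}. For the first one, let $d$ be large, and let $k$ be the largest integer with $3k\le d+2$ and $k\equiv d\bmod2$. Then $k=d/3+O(1)$, and $a=(d-k)/2$ is an integer with $a\ge k-1$. Proposition \ref{prop:reducible} below gives $Z(d)\ge2^{\binom{k-1}{2}}/k!$.
\end{proof}

\begin{thm}[Irreducible curves]\label{thm:irr}
For every $\varepsilon>0$ and every large enough $d$ divisible by $6$, we have
\[
\exp(d^{2-\varepsilon})\le Z_{\mathrm{irr}}(d)\le\exp(53\,d^2).
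\]
The lower bound is attained by curves all of whose singular points have a single branch.
\end{thm}

The upper bound is contained in Theorem \ref{thm:main}. The lower bound is proved in subsection \ref{sec:irr}.

\begin{cor}[Fields of definition]
Every irreducible equisingular family of plane curves of degree $d$ is defined over a number field of degree at most $\exp(53\,d^2)$.
\end{cor}

\begin{proof}
The sets $V(\bmu)$ are defined over $\mathbb Q$. The absolute Galois group permutes their components, with orbits of size at most $F(d)$.
\end{proof}

\subsection{Totally tangent lines}

The invariant used here is the splitting of a triangle of tangent lines in a double cover. It is a case of Shirane's connected number \cite{Shi}, and it is closely related to the linking invariant of Guerville-Ball\'e and Meilhan \cite{GM}. Bannai and Ohno used it in \cite{BO}, in the language of two-graphs, for the bitangents of a quartic.

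\begin{prop}\label{prop:reducible}
Let $k\ge4$ and $a\ge k-1$. There is a Zariski tuple of at least $2^{\binom{k-1}{2}}/k!$ curves of degree $k+2a$. Each of them is the union of $k$ lines in general position and of a smooth curve of degree $2a$ which is simply tangent to each line at $a$ points.
\end{prop}

\begin{proof}
Let $L_1,\dots,L_k$ be lines in general position, let $A$ be their union and let $\ell=0$ be its equation. Choose a vector $p_{ij}=p_{ji}$ in $\CC^3$ representing $L_i\cap L_j$. Let $\sigma=(\sigma_{ij})$ be any family of signs with $\sigma_{ij}=\sigma_{ji}$.

\emph{Construction.} By interpolation, there are forms $g_i$ of degree $a$ on $L_i$ such that $g_i(p_{ij})=1$ and $g_j(p_{ij})=\sigma_{ij}$ for $i<j$. Since $a\ge k-1$, there is a form of degree $a$ on $L_i$ with simple roots which vanishes at the $k-1$ nodes of $A$ on $L_i$. Adding a large multiple of it, we may assume that $g_i$ has simple roots.

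The squares $g_i^2$ agree at the nodes, so they define a section of $\mathcal O_A(2a)$. Since $H^1(\PP^2,\mathcal O(2a-k))=0$, this section is the restriction of a form $G_0$ of degree $2a$. Put $G=G_0+\ell H$, with $H$ a generic form of degree $2a-k$, and let $B_\sigma$ be the curve $G=0$. By Bertini's theorem, $B_\sigma$ is smooth outside $A$. A point $p$ of $B_\sigma\cap A$ is a root of some $g_i$, so it is not a node of $A$ and $d\ell(p)\ne0$. Hence $dG(p)=dG_0(p)+H(p)\,d\ell(p)$ is nonzero for generic $H$. Thus $B_\sigma$ is smooth, and it meets $L_i$ at $a$ points, each with multiplicity $2$. The combinatorial type of $C_\sigma=A\cup B_\sigma$ does not depend on $\sigma$.

\emph{The invariant.} Since $H_1(\PP^2\setminus B_\sigma,\ZZ)=\ZZ/2a\ZZ$, the complement of $B_\sigma$ has a unique connected double cover, namely $w^2=G$. Over $L_i\setminus B_\sigma$, this cover has exactly two sections, $w=\pm g_i$. So it has a section over $(L_i\cup L_j\cup L_l)\setminus B_\sigma$ if and only if the product
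\[
\tau_\sigma(i,j,l)=\sigma_{ij}\sigma_{jl}\sigma_{li}
\]
is equal to $1$.

A homeomorphism $(\PP^2,C_\sigma)\to(\PP^2,C_{\sigma'})$ preserves the singular points, so it maps components to components. It maps $B_\sigma$ to $B_{\sigma'}$, since these are the only components of positive genus. It thus permutes the lines and identifies the double covers. Therefore $\tau_\sigma$ and $\tau_{\sigma'}$ differ by a permutation of $\{1,\dots,k\}$. The values $\tau_\sigma(i,j,k)$, for $i<j<k$, can be prescribed arbitrarily. So the curves $C_\sigma$ have at least $2^{\binom{k-1}{2}}/k!$ topological types.
\end{proof}

\begin{cor}[Affine curves]
The pairs $(\CC^2,C)$, with $C$ a reduced affine curve of degree $d$, have $\exp(\Theta(d^2))$ homeomorphism classes.
\end{cor}

\begin{proof}
Adding the line at infinity gives a projective curve of degree $d+1$ with a marked component. So there are at most $(d+1)T(d+1)$ classes. Conversely, take the curves $C_\sigma$ of degree $d+1$, with $L_k$ as the line at infinity. Since $H_1(\CC^2\setminus B_\sigma,\ZZ)=\ZZ$, the connected double cover is again unique. The above argument applies to the remaining $k-1$ lines, and gives at least $2^{\binom{k-2}{2}}/(k-1)!$ classes.
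\end{proof}

\subsection{Proof of Theorem \ref{thm:irr}}\label{sec:irr}

We use curves $P^3+Q^2=0$ and their triple covers, which go back to Zariski \cite{Zar}. We put on such a curve many singular points of pairwise distinct types, and we choose freely which of them lie on $P=Q=0$. We use two standard facts, for which we refer to \cite{GLS1}: the characteristic exponents of a branch are topological invariants, and a germ with Milnor number $\mu$ is determined up to a change of coordinates by its jet of order $\mu+1$. We denote by $\m$ the maximal ideal of $\CC\{x,y\}$.

\subsubsection{Local models}

\begin{notations}
Let $M\ge g\ge1$ be integers. We put
\[
m=3^g,\qquad b=m(2M+1),\qquad L=5mb+2 .
\]
For a subset $\nu=\{\nu_1<\dots<\nu_g\}$ of $\{1,\dots,M\}$, we put $\kappa_j=\nu_j+3^{-j}$. We denote by $h_\nu$ the minimal polynomial over $\CC\{x\}$ of $y_1=\sum_{j=1}^gx^{\kappa_j}$. It is a Weierstrass polynomial of degree $m$ in $y$. Finally we put
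\[
f_\nu=(x^b)^3+h_\nu^2 .
\]
\end{notations}

\begin{lem}\label{lem:models}
The $\binom Mg$ germs $f_\nu$ are irreducible, of multiplicity $2m$, and of pairwise distinct topological types. A germ congruent to $f_\nu$ modulo $\m^L$ has the same type as $f_\nu$.
\end{lem}

\begin{proof}
Let $y_1,\dots,y_m$ be the roots of $h_\nu$. For $i\ne1$ we have $\ord_x(y_1-y_i)\le\kappa_g<M+1$. The number $\theta=\sum_{i\ne1}\ord_x(y_1-y_i)$ belongs to $\frac1m\ZZ$ and satisfies $\theta<(m-1)(M+1)$. Hence $\kappa=3b/2-\theta$ is greater than $M+1$. We have
\[
h_\nu(x,y_1+z)=z\prod_{i\ne1}(z+y_1-y_i).
\]
So the Newton polygon of the equation $h_\nu(x,y_1+z)=\sqrt{-1}\,x^{3b/2}$ gives a solution $z$ of order $\kappa$, and $y_1+z$ is a root of $f_\nu$.

Since $b$ and $m$ are odd, the denominator of $\kappa$ is even. The denominator of $\kappa_g$ is $m$. So this root has at least $2m$ conjugates. As $f_\nu$ is a Weierstrass polynomial of degree $2m$, it is irreducible. Since $\kappa_1>1$, its multiplicity is $2m$ and its characteristic exponents are $\kappa_1,\dots,\kappa_g,\kappa$. They determine $\nu$.

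The order of $\partial_yf_\nu=2h_\nu\,\partial_yh_\nu$ at each root of $f_\nu$ is $3b/2+\theta<5b/2$. The Milnor number is at most the intersection multiplicity of $f_\nu$ and $\partial_yf_\nu$, by \cite{Tei}. So it is at most $5mb$, and the last assertion follows from finite determinacy.
\end{proof}

\subsubsection{The curves}

Let $a$ and $\rho$ be positive integers such that
\begin{equation}\label{eq:conditions}
\rho L\le a\quad\text{and}\quad\rho^2\le\binom Mg .
\end{equation}
Let $\Gamma=\{1,\dots,\rho\}^2\subset\CC^2$. We attach pairwise distinct subsets $\nu(p)$ to the points $p$ of $\Gamma$. At each of these points we use translated coordinates, still denoted by $(x,y)$.

\begin{prop}\label{prop:curves}
For every subset $I$ of $\Gamma$, there are forms $P$ and $Q$ of degrees $2a$ and $3a$ such that the curve $C_I$ defined by $P^3+Q^2=0$ has the following properties.
\begin{enumerate}
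\item At each point $p$ of $\Gamma$, it has the type of $f_{\nu(p)}$.
\item The value of $(P,Q)$ is $(0,0)$ on $I$, and $(-1,1)$ on $\Gamma\setminus I$.
\item Its other singular points are $6a^2-mb\,|I|$ ordinary cusps.
\end{enumerate}
In particular $C_I$ is an irreducible curve of degree $6a$, and its combinatorial type depends only on $|I|$.
\end{prop}

\begin{proof}
At each point $p$ of $\Gamma$, we impose modulo $\m^L$ the congruence
\[
(P,Q)\equiv\big(x^b,\,h_{\nu(p)}\big)\ \text{ if }p\in I,\qquad
(P,Q)\equiv\Big(-1,\,\sqrt{1+f_{\nu(p)}}\Big)\ \text{ if }p\notin I .
\]
In both cases $P^3+Q^2\equiv f_{\nu(p)}$. So these congruences imply (2), and also (1) by Lemma \ref{lem:models}.

In homogeneous coordinates $[X:Y:W]$, put $U=\prod_{i=1}^\rho(X-iW)$ and $V=\prod_{i=1}^\rho(Y-iW)$. The set of common zeros of $U$ and $V$ in $\PP^2$ is $\Gamma$. In the chart $W=1$, the algebra $\CC[X,Y]/(U^L,V^L)$ is spanned by monomials of degree less than $2\rho L\le2a$, and it surjects onto $\prod_{p\in\Gamma}\mathcal O_p/\m_p^L$. So the congruences define a nonempty affine space $\mathcal A$ of pairs $(P,Q)$.

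We can add arbitrary multiples of $U^L$ and $V^L$, of the right degree, to $P$ and to $Q$. Since $2a>\rho L$, at each point $p$ of $\PP^2\setminus\Gamma$ the map $\mathcal A\to\CC^6$ given by the $1$-jets of $P$ and $Q$ is surjective. Each of the following two conditions at $p$ has codimension $3$:
\begin{itemize}
\item $P=Q=0$ and $dP\wedge dQ=0$,
\item $PQ\ne0$, $P^3+Q^2=0$ and $3P^2dP+2Q\,dQ=0$.
\end{itemize}
As $p$ varies in a surface, a generic pair in $\mathcal A$ satisfies neither of them outside $\Gamma$. The singular points of $C_I$ outside $\Gamma$ are then the common zeros of $P$ and $Q$. The intersection is transverse there, so they are ordinary cusps.

For $p$ in $I$, the ideal $(x^b,h_{\nu(p)})$ has colength $mb$, so it contains $\m^{mb}$. Since $L>mb$, it is equal to $(P,Q)$ by Nakayama's lemma. B\'ezout's theorem now gives (3).

The curve $C_I$ has finitely many singular points, and each of them has one branch. Two distinct components would meet at a point with at least two branches. So $C_I$ is reduced and irreducible.
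\end{proof}

\subsubsection{Triple covers}

\begin{defn}[Total points]
Let $Y$ be an unramified cover of degree $3$ of $\PP^2\setminus C_I$. A point $p$ of $\Gamma$ is \emph{total} for $Y$ if there is no neighbourhood $O$ of $p$ such that $Y$ has a continuous section over $O\setminus C_I$.
\end{defn}

\begin{lem}\label{lem:total}
There is a cover $Y_I$ of degree $3$ of $\PP^2\setminus C_I$ whose set of total points is $I$.
\end{lem}

\begin{proof}
The cubic $z^3+3Pz+2Q$, with $z$ in the total space of $\mathcal O(a)$, has discriminant $-108(P^3+Q^2)$. So its zero set is an unramified cover $Y_I$ of degree $3$ outside $C_I$. At a point of $\Gamma\setminus I$, the cubic is $(z-1)^2(z+2)$, and its simple root gives a local section.

Let $p$ be in $I$, and suppose that there is a section over $O\setminus C_I$. It is holomorphic and bounded near $p$. So it extends to a holomorphic root $z_0$ of the cubic, with $z_0(p)=0$. The discriminant is then divisible by $(z_0^2+P)^2$, which vanishes at $p$. This is impossible, because $C_I$ is reduced.
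\end{proof}

\begin{lem}\label{lem:fibres}
For each $I$, there are at most $6^{6a}$ subsets $I'$ of $\Gamma$ such that $C_{I'}$ has the same topological type as $C_I$.
\end{lem}

\begin{proof}
Let $\phi:(\PP^2,C_I)\to(\PP^2,C_{I'})$ be a homeomorphism. The singularities at the points of $\Gamma$ have pairwise distinct types, and none of them is an ordinary cusp. So $\phi$ fixes each point of $\Gamma$. Hence $\phi^*Y_{I'}$ is a cover of degree $3$ of $\PP^2\setminus C_I$ whose set of total points is $I'$. By the Zariski--Lefschetz theorem, $\pi_1(\PP^2\setminus C_I)$ is generated by $6a$ meridians lying on a generic line, see \cite{ACT}. This group has at most $6^{6a}$ morphisms to the symmetric group $\mathfrak S_3$. So there are at most $6^{6a}$ isomorphism classes of such covers.
\end{proof}

\subsubsection{Conclusion}

Fix $g\ge5$ with $4/g<\varepsilon$, and let $d=6a$ be large. Take
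\[
M=\lceil g\,a^{2/g}\rceil\quad\text{and}\quad\rho=\lfloor a/L\rfloor .
\]
We have $\binom Mg\ge(M/g)^g\ge a^2\ge\rho^2$, so the conditions \eqref{eq:conditions} hold. Moreover $L=O(a^{2/g})$, with a constant depending only on $g$. Hence $r=\rho^2$ satisfies $r\ge c_g\,d^{2-4/g}$ for some $c_g>0$.

There are at least $2^r/(r+1)$ subsets $I$ of $\Gamma$ with $|I|=\lfloor r/2\rfloor$. By Proposition \ref{prop:curves}, the corresponding curves are irreducible and have the same combinatorial type. By Lemma \ref{lem:fibres},
\[
Z_{\mathrm{irr}}(d)\ge\frac{2^r}{(r+1)\,6^{d}} .
\]
Since $2-4/g>\max(1,2-\varepsilon)$, the right hand side is at least $\exp(d^{2-\varepsilon})$ for large $d$.\qed

\begin{thebibliography}{99}

\bibitem{Art}
E.~Artal Bartolo.
\newblock Sur les couples de Zariski.
\newblock {\em J. Algebraic Geom.}, 3:223--247, 1994.

\bibitem{ACT}
E.~Artal Bartolo, J.~I. Cogolludo, and H.~Tokunaga.
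\newblock A survey on Zariski pairs.
\newblock In {\em Algebraic geometry in East Asia, Hanoi 2005}, volume~50 of {\em Adv. Stud. Pure Math.}, pages 1--100. Math. Soc. Japan, 2008.

\bibitem{AT}
E.~Artal Bartolo and H.~Tokunaga.
\newblock Zariski $k$-plets of rational curve arrangements and dihedral covers.
\newblock {\em Topology Appl.}, 142:227--233, 2004.

\bibitem{BO}
S.~Bannai and M.~Ohno.
\newblock Two-graphs and the embedded topology of smooth quartics and its bitangent lines.
\newblock Preprint, 2018.

\bibitem{Deg}
A.~Degtyarev.
\newblock Zariski $k$-plets via dessins d'enfants.
\newblock {\em Comment. Math. Helv.}, 84:639--671, 2009.

\bibitem{Ful}
W.~Fulton.
\newblock {\em Intersection theory}.
\newblock Springer, second edition, 1998.

\bibitem{Gre}
M.~J. Greenberg.
\newblock Rational points in Henselian discrete valuation rings.
\newblock {\em Publ. Math. IH\'ES}, 31:59--64, 1966.

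\bibitem{GLS1}
G.-M. Greuel, C.~Lossen, and E.~Shustin.
\newblock {\em Introduction to singularities and deformations}.
\newblock Springer, 2007.

\bibitem{GLS2}
G.-M. Greuel, C.~Lossen, and E.~Shustin.
\newblock {\em Singular algebraic curves}.
\newblock Springer, 2018.

\bibitem{GM}
B.~Guerville-Ball\'e and J.-B. Meilhan.
\newblock A linking invariant for algebraic curves.
\newblock {\em Enseign. Math.}, 66, 2020.

\bibitem{LR}
L\^e D\~ung Tr\'ang and C.~P. Ramanujam.
\newblock The invariance of Milnor's number implies the invariance of the topological type.
\newblock {\em Amer. J. Math.}, 98:67--78, 1976.

\bibitem{Mat}
J.~Mather.
\newblock Notes on topological stability.
\newblock {\em Bull. Amer. Math. Soc.}, 49:475--506, 2012.

\bibitem{OK}
S.~Yu. Orevkov and V.~M. Kharlamov.
\newblock Asymptotic growth of the number of classes of real plane algebraic curves as the degree grows.
\newblock {\em J. Math. Sci.}, 113:666--674, 2003.

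\bibitem{Shi}
T.~Shirane.
\newblock Connected numbers and the embedded topology of plane curves.
\newblock {\em Canad. Math. Bull.}, 61:650--658, 2018.

\bibitem{Tei}
B.~Teissier.
\newblock Cycles \'evanescents, sections planes et conditions de Whitney.
\newblock {\em Ast\'erisque}, 7--8:285--362, 1973.

\bibitem{Tou}
J.-C. Tougeron.
\newblock {\em Id\'eaux de fonctions diff\'erentiables}.
\newblock Springer, 1972.

\bibitem{Zar}
O.~Zariski.
\newblock On the problem of existence of algebraic functions of two variables possessing a given branch curve.
\newblock {\em Amer. J. Math.}, 51:305--328, 1929.

\end{thebibliography}

\end{document}
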